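\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tX}{\widetilde X}
\newcommand{\tT}{\widetilde T}
\newcommand{\tmu}{\widetilde\mu}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}
\title{Rank-one transformations, rigid factors, and self-joinings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37A05, 37A25, 37A35; Secondary 03E15}
\keywords{rank-one transformation, factor, mild mixing, minimal self-joinings, coanalytic set}

\begin{abstract}
We prove three results on the factors and joinings of rank-one transformations. (a) There is a mildly mixing rank-one transformation without minimal self-joinings. This answers a question of Thouvenot in the negative. (b) There are two mildly mixing rank-one transformations that are unitarily equivalent and not disjoint, but are not isomorphic. (c) The sets of cutting and spacer parameters that define a mildly mixing transformation, a transformation with minimal self-joinings, or a prime transformation are all complete coanalytic. Thus the known explicit criteria for having a finite factor or an odometer factor have no counterpart for general factors.
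\end{abstract}

\maketitle \thispagestyle{empty}

\section{Introduction}

The background of this paper is von Neumann's problem \cite{vN} of deciding when two measure-preserving transformations are isomorphic. Foreman, Rudolph, and Weiss \cite{FRW} proved that isomorphism of ergodic transformations is not a Borel relation, but that it becomes Borel on the generic class of rank-one transformations. A rank-one transformation is given by its cutting and spacer parameters, and one would like to read its structure from these integers. Gao and Hill \cite{GH} did this for isomorphism and disjointness in a class of bounded constructions. Foreman, Gao, Hill, Silva, and Weiss \cite{FGHSW} characterized the parameters for which there is a finite factor, an odometer factor, or an isomorphism with an odometer. Danilenko and Vieprik \cite{DV} gave a general condition on the parameters for isomorphism.

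Two natural hopes remain. One is that rank-one transformations without rigid factors have only the obvious joinings, so that any two of them are either isomorphic or disjoint. The other is that the criteria of \cite{FGHSW} extend to a criterion for having a non-trivial proper factor of any kind. We show that both are false.

The first hope has a long history. A transformation without non-trivial rigid factors is called mildly mixing \cite{FW}. King \cite{Ki1} proved that a mildly mixing rank-one transformation is prime and commutes only with its powers. These are the two basic consequences of Rudolph's property of minimal self-joinings \cite{Ru}, and a question attributed to Thouvenot asks whether every mildly mixing rank-one transformation has that property. The answer is positive for mixing transformations (King \cite{Ki2}), for partially mixing transformations (King and Thouvenot \cite{KT}), and for bounded parameters (Ryzhikov \cite{Ry}). Chaika and Kra \cite{CK} constructed a prime rank-one transformation with many self-joinings, but it is rigid. We construct a mildly mixing rank-one transformation with infinitely many two-to-one ergodic self-joinings, and we list all of its ergodic self-joinings (Theorem~\ref{classification} and Corollary~\ref{thouvenot}). From it we obtain two mildly mixing rank-one transformations that are unitarily equivalent and not disjoint, yet not isomorphic (Theorem~\ref{pair}).

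As for the second hope, the criteria of \cite{FGHSW} require only quantifiers over countable sets, and so they define Borel sets of parameters. We prove that mild mixing, minimal self-joinings, and primeness each define a complete coanalytic set of parameters (Theorem~\ref{trees} and Corollary~\ref{nonborel}). Hence no criterion of that kind exists for any of them, although isomorphism itself is Borel in this class. That mild mixing is not Borel among \emph{all} transformations is a theorem of Kaufman; see \cite{Ke2}.

Several of our tools are borrowed. Random spacers are due to Ornstein \cite{Or}. Recognizing the product measure by comparing a joining with its translate goes back to del Junco, Rahe, and Swanson \cite{dJRS}. Quotients by subgroups of a non-abelian centralizer are a source of examples in \cite{dJR} and \cite{GW}, and trees are used to code dynamical properties in \cite{FRW}. The new ingredient is to let the spacers at one stage vary by multiples of the height used at an earlier stage. We do not decide whether light mixing, which lies between partial and mild mixing, forces minimal self-joinings in rank one.

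Section~\ref{Pre} fixes terminology and recalls the facts we use. Section~\ref{Sec} introduces a family of rank-one constructions and proves one estimate on their joinings, from which everything else follows. Section~\ref{Mild} answers Thouvenot's question, and Section~\ref{Iso} gives the non-isomorphic pair. Section~\ref{Fac} treats the existence of factors.

\section{Preliminaries}\label{Pre}

\subsection{Factors and joinings}\label{facts}
A transformation is an invertible measure-preserving map of a non-atomic standard probability space $(X,\mu)$. Null sets are ignored. A \emph{factor} of $T$ is an invariant sub-$\sigma$-algebra, and $T$ is \emph{prime} if its only factors are the trivial and the full $\sigma$-algebra. Given integers $m_i\to\infty$, the sets $A$ with $\mu(T^{m_i}A\sd A)\to0$ form a factor, the \emph{rigid factor along $(m_i)$}. We call $T$ \emph{rigid} if one of these factors is the full $\sigma$-algebra, and \emph{mildly mixing} if all of them are trivial. In the latter case every function $f$ with $f\circ T^{m_i}\to f$ in measure is constant.

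A \emph{self-joining} of $T$ is a $T\times T$-invariant probability measure on $X\times X$ with both marginals $\mu$. The \emph{off-diagonal} $\Delta^e$, for $e\in\Z$, is the distribution of $(x,T^ex)$. An ergodic $T$ has (two-fold) \emph{minimal self-joinings} if each of its ergodic self-joinings is $\mu\times\mu$ or an off-diagonal. Joinings of two different transformations are defined similarly, and the two are \emph{disjoint} if the product measure is their only joining.

We use the following facts about an ergodic $T$. For (1)--(4) see \cite{Gl}.
\begin{enumerate}
\item The self-joinings form a compact set under convergence on measurable rectangles. Each is an average of ergodic self-joinings, and distinct ergodic self-joinings are mutually singular.
\item Self-joinings correspond bijectively to Markov operators $Q$ on $L^2(\mu)$ commuting with $T$, where $Qf(x)$ is the conditional expectation of $f(y)$ given $x$. The measure $\mu\times\mu$ corresponds to the projection $\Theta$ onto the constants. The conditional expectation onto a factor is such an operator.
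\item If $T^q$ is ergodic, then $\mu\times\mu$ is the only self-joining invariant under $I\times T^q$.
\item A rigid transformation has uncountable centralizer. Hence a prime transformation with countable centralizer is mildly mixing. A transformation with minimal self-joinings is prime and commutes only with its powers.
\item Every proper factor of a rank-one transformation is rigid \cite{Ki1}. Hence a mildly mixing rank-one transformation is prime.
\end{enumerate}

\subsection{Rank-one transformations}\label{rankone}
We follow the notation of \cite{FGHSW}. A rank-one transformation is determined by a cutting parameter $r_n>1$ and a spacer parameter $s_{n,i}\geq0$, for $n\in\N$ and $0<i\leq r_n$. The stage-$n$ tower has base $B_n$ and height $h_n$, with $h_0=1$. It is cut into $r_n$ columns of equal width, the \emph{$n$-blocks}. We place $s_{n,i}$ spacers on the $i$th block and stack the results to form the stage-$(n+1)$ tower. The measure is finite when $\sum_n(h_{n+1}-r_nh_n)/h_{n+1}<\infty$, and the transformation is then ergodic. We write $[i]_k$ for the residue of $i$ in $\{0,\dots,k-1\}$.

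Let $X_n$ be the union of the levels of the stage-$n$ tower, and put $\ell_n(x)=i$ for $x\in T^iB_n$, $0\le i<h_n$. A point $x\in X_m$ is specified by $\ell_m(x)$ together with the index of the $n$-block that contains it, for each $n\geq m$. Under the normalized measure on $X_m$ these coordinates are independent and uniformly distributed. In particular, $x$ is determined by the values $\ell_n(x)$ for large $n$.

Conversely, a transformation is rank-one if it has a sequence of Rokhlin towers, not necessarily nested, such that every measurable set is a limit in measure of unions of their levels \cite{Ba,Fe}.

A \emph{stage-$m$ function} is a function $F:X\times X\to[0,1]$ that vanishes off $X_m\times X_m$ and depends only on $(\ell_m(x),\ell_m(y))$ on $X_m\times X_m$. It is also a stage-$n$ function for each $n\geq m$. The levels generate the $\sigma$-algebra. So the total variation distance between self-joinings $\lambda$ and $\lambda'$ is the supremum of $|\int F\,d\lambda-\int F\,d\lambda'|$ over all such $F$ and $m$. It equals $1$ exactly when they are mutually singular.

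\subsection{Sets of parameters}
The cutting and spacer parameters with finite measure form a Borel subset $\mathcal R$ of a countable product of copies of $\N$. Cutting and stacking intervals gives a Borel map from $\mathcal R$ to the Polish group of transformations of $[0,1)$. A \emph{tree} is a subset of $\N^{<\N}$ closed under initial segments. The set of trees with no infinite branch is complete coanalytic. A coanalytic set to which it reduces continuously is again complete coanalytic, and in particular is not Borel; see \cite{Ke1}.

\subsection{Sequences with almost independent pairs}
The following is a version of Ornstein's lemma \cite{Or}.

\begin{lemma}\label{ornstein}
Let $N\geq2$. For all sufficiently large $R$ there is a map $u:\{0,\dots,R-1\}\to\{0,\dots,N-1\}$ with $u(0)=0$ and the following property. Let $0<|\delta|\leq R-R/N$, and choose $b$ uniformly among the integers of a given parity such that $b,b+\delta\in[0,R)$. Then the distribution of $(u(b),u(b+\delta))$ is within $1/N$ of uniform in total variation.
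\end{lemma}

\begin{proof}
Choose the values of $u$ independently and uniformly. Fix $\delta$ and the parity, and let $\nu\geq R/(3N)$ be the number of admissible $b$. The number of these $b$ that give a prescribed pair of values has mean $\nu/N^2$. It depends on at most $2\nu$ values of $u$, and changing one value changes it by at most $2$. By the bounded differences inequality, it deviates from its mean by more than $\nu/N^3$ with probability at most $2\exp(-\nu/(4N^6))$. There are at most $4RN^2$ choices of $\delta$, parity, and pair. So for large $R$ some $u$ has no such deviation, and all the distances in question are at most $1/(2N)$. Resetting $u(0)$ to $0$ adds at most $1/\nu\leq1/(2N)$.
\end{proof}

For the rest of the paper let $N_n=2^{n+1}$. Fix even integers $R_n\geq2N_{n+1}^2$ and maps $u_n$ that satisfy Lemma~\ref{ornstein} with $N=N_n$ and $R=R_n$.

\section{Joinings of towers divided into sections}\label{Sec}

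Our examples are built by dividing each tower into sections and displacing the blocks of each section by a common pseudo-random amount. If two points lie in different sections, their relative position is blurred by these displacements. This section makes that precise.

Given integers $M_n\geq1$, set $H_{-1}=h_0=1$ and
$$r_n=R_nM_n,\qquad L_n=2N_nH_{n-1},\qquad H_n=h_n+L_n,\qquad h_{n+1}=r_nH_n.$$
Divide the stage-$(n+1)$ tower into $r_n$ consecutive \emph{slots} of height $H_n$, numbered from $0$. Group them into $R_n$ consecutive \emph{sections} of $M_n$ slots, also numbered from $0$. Slot $j$ contains one $n$-block, which starts $w_n(j)$ levels above the bottom of the slot. Here $w_n(0)=0$ and $0\leq w_n(j)\leq L_n$. Equivalently, the spacer parameter is
$$s_{n,j}=L_n+w_n(j)-w_n(j-1)\quad(0<j<r_n),\qquad s_{n,r_n}=L_n-w_n(r_n-1).$$
We always take $w_n$ of the form
\begin{equation}\label{wn}
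w_n(j)=q_n\,\bigl[u_n(\lfloor j/M_n\rfloor)\bigr]_{K_n}+v_n(j),
\end{equation}
where $1\leq q_n\leq H_{n-1}$, the integer $K_n\geq2$ divides $N_n$, and $v_n$ has period $2M_n$.

Since $r_{n-1}\geq2N_n^2$, the measure is finite, and for $n\geq1$ we have
\begin{equation}\label{sizes}
\frac{L_n}{H_n}\leq\frac1{N_n},\qquad \mu(X\setminus X_n)\leq\frac2{N_n},\qquad \frac{q_n}{h_n}\leq\frac1{N_n}.
\end{equation}

For $x\in X_{n+1}$ let $j_n(x)$ be its slot and $b_n(x)$ its section, and put
$$\alpha_n(x)=\ell_{n+1}(x)-j_n(x)H_n-w_n(j_n(x)).$$
Then $x\in X_n$ if and only if $0\leq\alpha_n(x)<h_n$, and in that case $\alpha_n(x)=\ell_n(x)$. For almost every $x$ we have $j_n(Tx)=j_n(x)$ for all large $n$. Define
$$D_n=\{(x,y)\in X_{n+1}\times X_{n+1}: b_n(x)\neq b_n(y)\}.$$
Call $G\subseteq D_n$ \emph{admissible} if, for $(x,y)\in D_n$, membership in $G$ depends only on $(j_k(x),j_k(y))_{k>n}$. If $S$ is a finite set of stages, then $D_S=\bigcup_{n\in S}D_n$ is the disjoint union of the admissible sets
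\begin{equation}\label{Gn}
G_n=D_n\setminus\bigcup_{k\in S,\ k>n}D_k\qquad(n\in S).
\end{equation}
We use the notation $D_S$ for infinite $S$ as well.

\begin{lemma}\label{blur}
Let $\lambda$ be a self-joining, let $n\geq1$, and let $G\subseteq D_n$ be admissible. There is a measure $\nu$ on $\Z^2$, of total mass $\lambda(G)$, such that for every $\Phi:\Z^2\to[0,1]$,
$$\left|\int_G\Phi(\alpha_n(x),\alpha_n(y))\,d\lambda-\int\frac1{K_n}\sum_{U=0}^{K_n-1}\Phi(\alpha,\beta-q_nU)\,d\nu(\alpha,\beta)\right|\leq\frac4{N_n}.$$
\end{lemma}

\begin{proof}
On $X_{n+1}\times X_{n+1}$ condition on the following data:
\begin{itemize}
\item the heights of $x$ and $y$ above the bottoms of their sections;
\item the difference $\delta=b_n(y)-b_n(x)$;
\item the sequence $(j_k(x),j_k(y))_{k>n}$.
\end{itemize}
The map $(T\times T)^{M_nH_n}$ preserves $\lambda$. Unless one of the points is in the last section, it preserves these data and increases $b_n(x)$ by $1$. So, given the data, $b=b_n(x)$ is uniformly distributed among the integers with $b,b+\delta\in[0,R_n)$.

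Now add the parity of $b$ to the data. The data determine membership in $G$. By \eqref{wn} they also determine integers $\alpha^0$ and $\beta^0$ such that
$$\alpha_n(x)=\alpha^0-q_n[u_n(b)]_{K_n},\qquad \alpha_n(y)=\beta^0-q_n[u_n(b+\delta)]_{K_n}.$$
On $G$ we have $\delta\neq0$. If $|\delta|\leq R_n-R_n/N_n$, then by Lemma~\ref{ornstein} the conditional distribution of the two residues is within $1/N_n$ of uniform. If $|\delta|$ is larger, then $b$ is within $R_n/N_n$ of $0$ or of $R_n$. This has probability at most $2/N_n+2/R_n\leq3/N_n$.

Let $\nu$ be the distribution on $G$ of $(\alpha^0-q_nU',\beta^0)$, where $U'$ is independent of $(x,y)$ and uniform on $\{0,\dots,K_n-1\}$. The inequality follows.
\end{proof}

\begin{lemma}\label{shift}
Let $\lambda$ be a self-joining and let $F$ be a stage-$m$ function, $m\geq1$. Let $S$ be a set of stages $n\geq m$, each with $q_n=q$ and $K_n\geq K$. Then
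$$\left|\int_{D_S}\bigl(F(x,T^qy)-F(x,y)\bigr)\,d\lambda\right|\leq\frac1K+\frac{22}{N_m}.$$
\end{lemma}

\begin{proof}
By dominated convergence we may assume that $S$ is finite. Fix $n\in S$. On $X_{n+1}\times X_{n+1}$ we have $F(x,y)=\Phi(\alpha_n(x),\alpha_n(y))$, where $\Phi$ vanishes off $[0,h_n)^2$. There we also have $F(x,T^qy)=\Phi(\alpha_n(x),\alpha_n(y)+q)$, unless $y$ is outside $X_n$ or in one of its top $q$ levels. By \eqref{sizes} the exception has probability at most $3/N_n$.

Apply Lemma~\ref{blur} on the set $G_n$ of \eqref{Gn}, once to $\Phi(\alpha,\beta)$ and once to $\Phi(\alpha,\beta+q)$. The two averages over $U$ differ by at most $1/K_n$. Hence the integral over $G_n$ has absolute value at most $\lambda(G_n)/K+11/N_n$. Now sum over $n\in S$.
\end{proof}

\begin{proposition}\label{invariant}
Let $\lambda$ be an ergodic self-joining, and let $S$ be a set of stages on which $q_n$ has the constant value $q$. Suppose that, with positive probability, $(x,y)\in D_n$ for infinitely many $n\in S$. Then $\lambda$ is invariant under $I\times T^q$.
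\end{proposition}

\begin{proof}
The event in the hypothesis is $T\times T$-invariant, so it has probability $1$. Thus $\lambda(D_{S\cap[m,\infty)})=1$ for every $m$. Apply Lemma~\ref{shift} with $K=2$ to a fixed $F$, and let $m\to\infty$. It follows that $\lambda$ and its image under $I\times T^q$ are at distance at most $1/2$. Both are ergodic self-joinings, so they are equal.
\end{proof}

\section{Being mildly mixing without minimal self-joinings}\label{Mild}

Suppose that the $n$-blocks are stacked in long runs, with spacing $H_n+H_{n-1}$ in half of the runs and $H_n-H_{n-1}$ in the others. Seen from inside the $n$-blocks, $T^{H_n}$ then acts as $T^{H_{n-1}}$ on about half of the space and as $T^{-H_{n-1}}$ on the rest. So the unordered pair $\{T^{H_n},T^{-H_n}\}$ reproduces itself from stage to stage, and in the limit it gives a two-valued map commuting with $T$. Displacing the runs at random will remove all joinings not generated by this map and $T$.

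In this section and the next, $T$ is the transformation of Section~\ref{Sec} with $M_n=K_n=N_n$, $q_n=1$, and, for $0\leq i<N_n$,
$$w_n(bN_n+i)=\begin{cases}u_n(b)+iH_{n-1}&\text{if $b$ is even,}\\ u_n(b)+(N_n-1-i)H_{n-1}&\text{if $b$ is odd.}\end{cases}$$
Let $\sigma_n(x)=(-1)^{b_n(x)}$. Since each $R_n$ is even, the $\sigma_n$ with $n\geq m$ are independent fair signs on $X_m$. For $x,y\in X_n$ write
$$d_n=\ell_n(y)-\ell_n(x),\qquad t_n=j_n(y)-j_n(x).$$
If $b_n(x)=b_n(y)$, then
\begin{equation}\label{step}
d_{n+1}=d_n+t_n\bigl(H_n+\sigma_n(x)H_{n-1}\bigr).
\end{equation}

An \emph{orientation} of $x$ is a sequence $\eps=(\eps_n)$ of signs, defined for all large $n$, such that
$$\eps_{n-1}=-\sigma_n(x)\,\eps_n .$$
We identify orientations that agree for all large $n$. Each point has exactly two orientations, $\eps$ and $-\eps$, and $x$ and $Tx$ have the same ones. Let $\tX$ be the set of pairs $z=(x,\eps)$, with projection $\pi$ onto $X$. Give it the measure $\tmu$ that lies over $\mu$ and assigns equal weight to the two points of each fiber. Put
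$$\tT(x,\eps)=(Tx,\eps),\qquad \iota(x,\eps)=(x,-\eps).$$
We regard functions on $X$ as $\iota$-invariant functions on $\tX$.

When $x\in X_{n+1}$, the recursion determines $\eps_n$, and $\eps_n$ determines the orientation. On $\pi^{-1}(X_{n+1})$ the coordinates $\ell_{n+1},\eps_n,j_{n+1},j_{n+2},\dots$ are independent and uniform. Let $\mathcal P_n$ be the partition of $\pi^{-1}(X_{n+1})$ by the value of $(\ell_{n+1},\eps_n)$, with the complement as one more atom. These partitions increase and generate the $\sigma$-algebra of $\tX$.

Call $z=(x,\eps)$ \emph{$n$-good} if
\begin{itemize}
\item $x\in X_{n+1}$ and $H_n\leq\ell_{n+1}(x)<h_{n+1}-H_n$, and
\item for every $k>n$, the slot $j_k(x)$ is neither first nor last in its section.
\end{itemize}
The sets of $n$-good points increase with $n$. Their measures tend to $1$, because $\sum_k1/N_k<\infty$. For an $n$-good $z$ define $gz=(y,\eps)$, where $y\in X_{n+1}$ is given by
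\begin{equation}\label{defg}
\ell_{n+1}(y)=\ell_{n+1}(x)+\eps_nH_n,\qquad j_k(y)=j_k(x)+\eps_k\quad(k>n).
\end{equation}
The points $x$ and $y$ are in the same section at every stage $k>n$, so $\eps$ is an orientation of $y$.

\begin{lemma}\label{dihedral}
The map $g$ is a well-defined transformation of $\tX$. It commutes with $\tT$, and $\iota g\iota=g^{-1}$. For $a,e\in\Z$ and almost every $z=(x,\eps)$,
\begin{equation}\label{action}
\ell_{n+1}(g^a\tT^ez)=\ell_{n+1}(z)+a\eps_nH_n+e\qquad\text{for all large }n.
\end{equation}
Moreover, $\tT$ is ergodic.
\end{lemma}

\begin{proof}
Let $x$ and $y$ be as in \eqref{defg}. If $k>n$ and $d_k=\eps_{k-1}H_{k-1}$, then \eqref{step} gives
$$d_{k+1}=\eps_{k-1}H_{k-1}+\eps_kH_k+\eps_k\sigma_k(x)H_{k-1}=\eps_kH_k.$$
So $d_{k+1}=\eps_kH_k$ for all $k\geq n$. This shows that $gz$ does not depend on $n$ and that $g$ is injective. On the $n$-good set, $g$ fixes $\eps_n$ and the sections $b_k$, $k>n$. It translates $\ell_{n+1}$ and the positions of the slots within their sections by amounts that depend only on these fixed coordinates. Hence $g$ preserves $\tmu$, and so it is invertible. Formula \eqref{action} follows by iteration, and it implies the two commutation relations.

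Suppose that $\tT$ has a non-trivial invariant set. Since $T$ is ergodic, this set meets almost every fiber in one point. It therefore selects an orientation $\eps(x)$ with $\eps(Tx)=\eps(x)$. Then $\eps_n(Tx)=\eps_n(x)$ whenever $x$ is in a non-top level of $X_{n+1}$. Thus on $X_{n+1}$ the sign $\eps_n$ is a function of $(j_k)_{k>n}$ alone. For $n>m$ we have, on $X_{m+1}$,
$$\eps_m=(-1)^{n-m}\sigma_{m+1}\cdots\sigma_n\,\eps_n.$$
The fair sign $\sigma_n$ is independent of $\ell_{m+1}$ and of all $j_k$ with $k>m$, $k\neq n$. So on $X_{m+1}$ the function $\eps_m$ is orthogonal to every function of $\ell_{m+1},j_{m+1},\dots,j_{n-1}$. As $n$ is arbitrary, $\eps_m=0$, which is absurd.
\end{proof}

For $a\in\N$ and $e\in\Z$ let $\lambda_{a,e}$ be the distribution of $(\pi z,\pi g^a\tT^ez)$. It is a self-joining of $T$, and it is ergodic because $\tT$ is. We have $\lambda_{0,e}=\Delta^e$. If $a\geq1$, then by \eqref{action} the two orientations of $x$ give two different points $y$. So the conditional distribution of $y$ given $x$ has two atoms of mass $1/2$. The same holds for $x$ given $y$, and we say that $\lambda_{a,e}$ is \emph{two-to-one}.

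Under $\lambda_{a,e}$ we have $|d_{n+1}-e|=aH_n$ for all large $n$. Hence these joinings are mutually singular. They are also singular with respect to $\mu\times\mu$.

\begin{theorem}\label{classification}
Let $\lambda$ be a self-joining of $T$. The following are equivalent.
\begin{enumerate}
\item[\rm (i)] $\lambda$ is ergodic.
\item[\rm (ii)] $\lambda=\mu\times\mu$, or $\lambda=\lambda_{a,e}$ for some $a\in\N$ and $e\in\Z$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that $\lambda$ is ergodic and $\lambda\neq\mu\times\mu$. By Proposition~\ref{invariant} and fact (3) of Subsection~\ref{facts}, almost every pair lies in only finitely many $D_n$. Thus the sets
$$\Gamma_m=\{(x,y)\in X_m\times X_m: b_n(x)=b_n(y)\text{ for all }n\geq m\}$$
increase to a set of full measure. Fix $m\geq1$. On $\Gamma_m$ we have $|t_n|<N_n$ and $|d_{n+1}|<N_nH_n$ for $n\geq m$. For such $n$ put
$$e_n=d_{n+1}-t_nH_n,\qquad \tau_n=t_n+\sigma_{n+1}(x)\,t_{n+1}.$$
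We claim that almost everywhere on $\Gamma_m$ only finitely many $\tau_n$ are nonzero.

By \eqref{step}, $e_n=d_n+\sigma_n(x)t_nH_{n-1}$. For $n>m$ it follows that
\begin{equation}\label{division}
|e_n|<2N_nH_{n-1}=L_n<H_n/2,\qquad e_n=\tau_{n-1}H_{n-1}+e_{n-1}.
\end{equation}
Fix $n>m+1$. Divide $d_{n+1}$ by $H_n$ with least absolute remainder, divide that remainder by $H_{n-1}$, and continue in this way. By \eqref{division} the successive quotients are $t_n,\tau_{n-1},\dots,\tau_{m+1}$. So on $\Gamma_m$ these numbers are functions of $d_{n+1}$ alone. On the other hand, iterating $t_k=\tau_k-\sigma_{k+1}t_{k+1}$ gives
\begin{equation}\label{signed}
t_{m+1}=\tau_{m+1}+\sum_{k=m+2}^{n-1}\rho_k(x)\tau_k+\rho_n(x)t_n,\qquad \rho_k=\prod_{i=m+2}^k(-\sigma_i).
\end{equation}
The $\rho_k$ are independent fair signs on $X_m$.

Let $J\geq1$. Consider a value $d$ of $d_{n+1}$ on $\Gamma_m$ for which at least $J$ of the quotients $\tau_{m+2},\dots,\tau_{n-1}$ are nonzero. Let $Z_d$ be the set of $x\in X_m$ at which the right side of \eqref{signed}, formed with the quotients of $d$, has absolute value less than $N_{m+1}$. This set is a union of levels of the stage-$(n+1)$ tower. By the Erd\H os--Littlewood--Offord inequality \cite{Er}, a sum of $J$ nonzero integers with independent fair signs takes any given value with probability at most $J^{-1/2}$. Therefore $\mu(Z_d)\leq2N_{m+1}J^{-1/2}$.

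Since $\lambda$ is $T\times T$-invariant, the conditional distribution of $\ell_{n+1}(x)$ given $d_{n+1}=d$ is uniform on $h_{n+1}-|d|$ levels. Here $|d|\leq h_{n+1}/2$ and $\mu(X_{n+1})\geq1/2$. So the conditional probability that $x\in Z_d$ is at most $4\mu(Z_d)$. Every pair in $\Gamma_m$ with $d_{n+1}=d$ has $x\in Z_d$. Summing over $d$, we get
$$\lambda\bigl\{(x,y)\in\Gamma_m:\text{at least $J$ of }\tau_{m+2},\dots,\tau_{n-1}\text{ are nonzero}\bigr\}\leq8N_{m+1}J^{-1/2}.$$
Letting $n\to\infty$ and then $J\to\infty$ proves the claim.

Thus for almost every pair, $t_{n-1}=-\sigma_n(x)t_n$ and $e_n=e_{n-1}$ for all large $n$. Let $a$ and $e$ be the eventual values of $|t_n|$ and $e_n$. They are $T\times T$-invariant, so they are constant almost everywhere. There is an orientation $\eps$ of $x$ with $t_n=a\eps_n$ for all large $n$, and then $d_{n+1}=a\eps_nH_n+e$. By \eqref{action}, $y=\pi g^a\tT^e(x,\eps)$. So, given $x$, the point $y$ is almost surely an atom of the conditional measure of $\lambda_{a,e}$. Hence $\lambda\leq2\lambda_{a,e}$. Both joinings are ergodic, so they are equal. This proves that (i) implies (ii).

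For the converse only $\mu\times\mu$ remains to be considered. It is an average of ergodic self-joinings, and it is singular with respect to each of the countably many $\lambda_{a,e}$. By what we have just proved, it is itself ergodic.
\end{proof}

It is convenient to restate this in terms of operators. Call a probability measure $\kappa$ on $\Z^2$ \emph{even} if it is invariant under $(a,e)\mapsto(-a,e)$. For even $\kappa$ put
$$Q_\kappa f=\sum_{a,e}\kappa(a,e)\,f\circ g^a\tT^e\qquad(f\in L^2(\mu)).$$
Since $\iota g\iota=g^{-1}$, this function is $\iota$-invariant, so $Q_\kappa$ acts on $L^2(\mu)$. We have $Q_\kappa Q_{\kappa'}=Q_{\kappa*\kappa'}$ and $Q_\kappa^*=Q_{\check\kappa}$, where $\check\kappa(a,e)=\kappa(-a,-e)$. The joining $\lambda_{a,e}$ corresponds to the uniform measure on $\{(a,e),(-a,e)\}$. By Theorem~\ref{classification}, every Markov operator commuting with $T$ has the form
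\begin{equation}\label{markov}
c\,\Theta+(1-c)\,Q_\kappa,\qquad 0\leq c\leq1.
\end{equation}
By mutual singularity $c$ is unique, and so is $\kappa$ when $c<1$.

\begin{corollary}\label{thouvenot}
The rank-one transformation $T$ is mildly mixing and does not have minimal self-joinings.
\end{corollary}

\begin{proof}
The ergodic self-joining $\lambda_{1,0}$ is neither $\mu\times\mu$ nor an off-diagonal.

Write the conditional expectation onto a factor of $T$ in the form \eqref{markov}. It is idempotent, so $(1-c)^2=1-c$. If $c=1$, the factor is trivial. If $c=0$, then $\kappa*\kappa=\kappa$. The Fourier transform of $\kappa$ is then a continuous $\{0,1\}$-valued function on the two-torus, so it is identically $1$. Thus $Q_\kappa=I$, and the factor is the full $\sigma$-algebra. Hence $T$ is prime.

The graph of a transformation commuting with $T$ carries an ergodic self-joining, which by Theorem~\ref{classification} must be some $\Delta^e$. So the centralizer is countable, and $T$ is mildly mixing by fact (4).
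\end{proof}

\section{Being joined without being isomorphic}\label{Iso}

Two transformations with minimal self-joinings are either isomorphic or disjoint \cite{dJR}. We now show that this dichotomy fails for mildly mixing rank-one transformations. The maps $g$ and $\iota$ generate an infinite dihedral group, which has two conjugacy classes of reflections. Dividing $\tX$ by $\iota$ gives $T$. We divide by a reflection from the other class.

Let $\theta=g\iota$. This is an involution commuting with $\tT$. It has no fixed points, since it replaces $\eps$ by $-\eps$. Let $(X',\mu',T')$ be the quotient of $(\tX,\tmu,\tT)$ by $\theta$.

\begin{theorem}\label{pair}
The transformations $T$ and $T'$ are rank-one, mildly mixing, and prime. They are unitarily equivalent and not disjoint, but they are not isomorphic.
\end{theorem}

\begin{proof}
We first check that $T'$ is rank-one. Let $Y_n$ be the set of $n$-good points with $\eps_n=1$. It is a Rokhlin tower for $\tT$ whose levels are given by $\ell_{n+1}$, and $\tmu(Y_n)\to1/2$. By \eqref{defg}, the points of $\theta Y_n$ have $\eps_n=-1$. So $Y_n$ projects injectively onto a Rokhlin tower for $T'$, whose measure tends to $1$. The preimage in $\tX$ of a measurable subset of $X'$ is approximated by unions of atoms of $\mathcal P_n$. Each such atom meets $Y_n$ in one level or not at all. So the subset is approximated by unions of levels of the projected towers, and $T'$ is rank-one by Subsection~\ref{rankone}.

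The two projections of $\tX$ define a joining of $T$ and $T'$ with finite fibers. Hence $T$ and $T'$ are not disjoint. Identify $L^2(\mu')$ with the $\theta$-invariant functions on $\tX$. The conditional expectation $P:L^2(\mu)\to L^2(\mu')$ intertwines $T$ with $T'$, and
$$Pf=\frac{f+f\circ\theta}2=\frac{f+f\circ g^{-1}}2,\qquad P^*\varphi=\frac{\varphi+\varphi\circ\iota}2=\frac{\varphi+\varphi\circ g}2.$$
Therefore $P^*P=Q_\kappa$, where $\kappa$ has masses $\frac14,\frac12,\frac14$ at $(-1,0),(0,0),(1,0)$.

Suppose that $T'$ is isomorphic to $T$. Composing $P$ with an isomorphism gives a Markov operator $Q$ that commutes with $T$ and satisfies $Q^*Q=Q_\kappa$. By the uniqueness in \eqref{markov}, $Q=Q_{\kappa'}$ for an even $\kappa'$ with $\check\kappa'*\kappa'=\kappa$. If $\kappa'$ is carried by $\{0\}\times\Z$, then so is $\kappa$. Otherwise $\kappa'$ charges $(a,e)$ and $(-a,e)$ for some $a\geq1$, and then $\kappa$ charges $(2a,0)$. Both conclusions are false, so $T$ and $T'$ are not isomorphic.

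Next we show that no nonzero real $\varphi\in L^2(\tmu)$ satisfies $\varphi\circ g=-\varphi$. If $z$ is $n$-good, then $\tT^{H_n}z$ and $g^{\eps_n}z$ lie in the same atom of $\mathcal P_n$. The map $z\mapsto g^{\eps_n}z$, taken to be $g$ where $\eps_n$ is undefined, sends $\tmu$ to a measure bounded by $2\tmu$. Approximating $\varphi$ by $\mathcal P_m$-measurable functions, we conclude that every solution satisfies
\begin{equation}\label{minus}
\varphi\circ\tT^{H_n}\to-\varphi\qquad\text{in }L^2(\tmu).
\end{equation}
Consequently, any sum or product of two solutions that is $\iota$-invariant defines a function on $X$ that is rigid along $(2H_n)$. By Corollary~\ref{thouvenot} it is constant.

If $\varphi$ is a solution, so is $\varphi\circ\iota$. Then $\varphi+\varphi\circ\iota$ is a constant solution, so it is $0$. Thus every solution changes sign under $\iota$, and the product of any two solutions is constant. Apply this to $\varphi\cdot\varphi$ and $\varphi\cdot(\varphi\circ\tT)$. If $\varphi\neq0$, we get $\varphi\circ\tT=\pm\varphi$. But $H_n$ is even for $n\geq1$, so this contradicts \eqref{minus}.

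It follows that $P$ and $P^*$ are injective. The polar decomposition of $P$ now gives a unitary operator intertwining $T$ with $T'$. Mild mixing is preserved by unitary equivalence, so $T'$ is mildly mixing. It is prime by fact (5).
\end{proof}

In particular, $T$ and $T'$ have no common non-trivial factor. The proof also shows that they are intertwined by an injective Markov operator with dense range. Fr\k{a}czek and Lema\'nczyk \cite{FL} showed that this relation, called Markov quasi-similarity, does not imply isomorphism in general. Theorem~\ref{pair} shows that it does not do so even in rank one.

\section{Factoring onto some rigid transformation}\label{Fac}

Suppose that the $n$-blocks are displaced by small multiples of an earlier slot height $H_p$. A set that is periodic with period $H_p$ hardly notices these displacements. A small change therefore makes it periodic with period $H_n$. If this can be repeated forever, the sets converge and generate a rigid factor. We will see that, in the following family, there is no other way for a factor to arise.

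A \emph{parent function} is a partial function $p$ from $\N$ to $\N$ that is undefined at infinitely many stages and satisfies $p(n)<n$ wherever it is defined. If $p(n)$ is undefined, we call $n$ a \emph{root}. Otherwise $n$ is a \emph{child} of $p(n)$. An \emph{infinite chain} is a sequence $n_0<n_1<\cdots$ with $p(n_{k+1})=n_k$ for all $k$.

Let $T_p$ be the transformation of Section~\ref{Sec} with $M_n=1$, $v_n=0$, and
$$(q_n,K_n)=\begin{cases}(1,N_n)&\text{if $n$ is a root,}\\ (H_{p(n)},N_{p(n)})&\text{otherwise.}\end{cases}$$
Slots and sections now coincide. The numbers $r_n$, $h_n$, and $H_n$ do not depend on $p$. We write $T$ for $T_p$.

\begin{lemma}\label{parent}
Let $\lambda$ be a self-joining of $T$, and let $S$ be the set of children of a stage $m$. Then $\lambda(D_S\setminus D_m)\leq7/N_m$.
\end{lemma}

\begin{proof}
It is enough to prove the bound for finite subsets of $S$, so assume that $S$ is finite. Let $F$ be the indicator of the set of pairs in $X_{m+1}\times X_{m+1}$ with $j_m(x)=j_m(y)$. For $n\in S$ this is a stage-$n$ function. Let $\Phi$ be the corresponding function on $\Z^2$, which vanishes off $[0,h_n)^2$.

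Fix $\alpha$. The set of $\beta$ with $\Phi(\alpha,\beta)=1$ is a union of intervals of $H_m$ integers, at most one in each copy of the stage-$(m+1)$ tower. Their left endpoints differ by at least $h_{m+1}=r_mH_m$. Since $N_m\leq r_m$, a progression with $N_m$ terms and step $H_m$ meets this set at most once. So for the set $G_n$ of \eqref{Gn}, Lemma~\ref{blur} gives
$$\int_{G_n}F\,d\lambda\leq\frac{\lambda(G_n)}{N_m}+\frac4{N_n}.$$
Summing over $n\in S$ yields $\int_{D_S}F\,d\lambda\leq5/N_m$. Finally, $F=1$ off $D_m$, except on the complement of $X_{m+1}\times X_{m+1}$. That complement has measure at most $2/N_m$.
\end{proof}

\begin{theorem}\label{trees}
For every parent function $p$, the rank-one transformation $T_p$ is weakly mixing. Moreover, the following are equivalent.
\begin{enumerate}
\item[\rm (i)] $p$ has no infinite chain.
\item[\rm (ii)] $T_p$ has minimal self-joinings.
\item[\rm (iii)] $T_p$ is mildly mixing.
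\item[\rm (iv)] $T_p$ is prime.
\end{enumerate}
\end{theorem}

\begin{proof}
The map $T^{H_n}$ sends each slot of the stage-$(n+1)$ tower, except the last, onto the next one. Hence
\begin{equation}\label{next}
\Delta^{H_n}(D_n)\geq1-2/N_n.
\end{equation}
Let $n\to\infty$ through the roots, and apply Lemma~\ref{shift} with $S=\{n\}$, $m=n$, and $K=N_n$. It shows that every limit point of $\Delta^{H_n}$ is invariant under $I\times T$, and so equals $\mu\times\mu$. Thus $T$ is weakly mixing, and all its nonzero powers are ergodic.

Assume (i), and let $\lambda$ be an ergodic self-joining. Put
$$\mathcal A(x,y)=\{n:(x,y)\in D_n\}.$$
If $\mathcal A(x,y)$ is finite, then $\ell_n(y)-\ell_n(x)$ is eventually a constant $e$, and $y=T^ex$. If this happens with positive probability, then $\lambda$ is an off-diagonal.

Suppose instead that $\mathcal A(x,y)$ is almost surely infinite. By Lemma~\ref{parent} and the Borel--Cantelli lemma, for almost every pair there is $m_0$ such that every $m\geq m_0$ with a child in $\mathcal A(x,y)$ belongs to $\mathcal A(x,y)$. The infinite set $\mathcal A(x,y)\cup[0,m_0)$ is then closed under $p$ and contains no infinite chain. By K\"onig's lemma, $\mathcal A(x,y)$ contains infinitely many roots, or infinitely many children of a single stage $m$. One of these countably many alternatives has positive probability. By Proposition~\ref{invariant}, $\lambda$ is invariant under $I\times T$ or under some $I\times T^{H_m}$. So $\lambda=\mu\times\mu$ by fact (3). This proves (ii), which implies (iii) and (iv) by fact (4).

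Now let $n_0<n_1<\cdots$ be an infinite chain. We show that the rigid factor along $(H_{n_k})$ is non-trivial and proper, so that (iii) and (iv) both fail. After discarding initial terms we may assume that $N_{n_0}\geq32$. Define sets $E_k\subseteq\Z\cap[0,H_{n_k})$ and
$$A_k=\{x\in X_{n_k+1}:[\ell_{n_k+1}(x)]_{H_{n_k}}\in E_k\}$$
recursively. Let $E_0=\Z\cap[0,H_{n_0}/2)$. Let $E_{k+1}$ be the set of indices of those levels of the stage-$n_{k+1}$ tower that make up $A_k$.

Write $m=n_k$ and $n=n_{k+1}$. Measured from the bottom of slot $j$ of the stage-$(n+1)$ tower, $A_{k+1}$ occupies the levels $E_{k+1}$, and $A_k$ occupies the levels $E_{k+1}+w$. Here $w=w_n(j)$ is a multiple of $H_m$ smaller than $N_mH_m$. The set $E_{k+1}$ is a union of at most $h_n/h_{m+1}$ translates of
$$C=\{i:0\leq i<h_{m+1},\ [i]_{H_m}\in E_k\}.$$
By periodicity, $|C\sd(C+w)|\leq2w$. It follows that
$$\mu(A_k\sd A_{k+1})\leq\frac{2N_mH_m}{h_{m+1}}=\frac{2N_m}{r_m}\leq\frac1{N_m}.$$
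Also, $\mu(T^{H_m}A_k\sd A_k)\leq2/r_m\leq1/N_m$. So the $A_k$ converge to a set $A$ with
$$\mu(A\sd A_k)\leq2/N_{n_k},\qquad \mu(T^{H_{n_k}}A\sd A)\leq5/N_{n_k}.$$
Since $\mu(A_0)=\mu(X_{n_0+1})/2$, we have $1/4<\mu(A)<3/4$. Thus the rigid factor is non-trivial.

Finally, apply Lemma~\ref{parent} to $\Delta^{H_{n_k}}$ at the stages $n_{k-1},\dots,n_0$. Together with \eqref{next} it gives
$$\Delta^{H_{n_k}}(D_{n_0})\geq1-\frac2{N_{n_k}}-\sum_{i<k}\frac7{N_{n_i}}\geq1-\frac{16}{N_{n_0}}\geq\frac12.$$
The set $D_{n_0}$ is a finite union of rectangles that miss the diagonal. So $T^{H_{n_k}}$ does not converge to the identity, and the rigid factor is proper.
\end{proof}

\begin{corollary}\label{nonborel}
Each of the following properties defines a complete coanalytic, and hence non-Borel, subset of the space $\mathcal R$ of cutting and spacer parameters.
\begin{enumerate}
\item[\rm (i)] The transformation has minimal self-joinings.
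\item[\rm (ii)] The transformation is mildly mixing.
\item[\rm (iii)] The transformation is prime.
\end{enumerate}
More generally, no Borel subset of $\mathcal R$ contains all parameters with property {\rm (i)} and omits all parameters of weakly mixing transformations that are not prime.
\end{corollary}

\begin{proof}
Each property fails exactly when there is a witness satisfying a Borel condition. For (i), the witness is an ergodic self-joining other than $\mu\times\mu$ and the $\Delta^e$. For (ii), it is a non-trivial set $A$ with $\liminf_{m\to\infty}\mu(T^mA\sd A)=0$. For (iii), it is a non-trivial set $A$ together with a set at positive distance from the algebra generated by the $T^iA$, $i\in\Z$. So the three sets are coanalytic.

Enumerate $\N^{<\N}$ as $\xi_0,\xi_1,\dots$, with every sequence listed after its proper initial segments. Given a tree, put $p(2i)=2i'$ when $\xi_i$ is a nonempty member of the tree and $\xi_{i'}$ is obtained from it by deleting the last term. Let all other stages be roots. Then $p$ has an infinite chain if and only if the tree has an infinite branch. The parameters of $T_p$ at each stage depend on the membership of at most one sequence in the tree, so they are continuous functions of the tree. All the assertions now follow from Theorem~\ref{trees}.
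\end{proof}

We close with a pair of constructions that shows how little separates the two cases of Theorem~\ref{trees}.

\smallskip

\noindent{\bf Example.} Let $p(2k+2)=2k$ for all $k\in\N$, and let all other stages be roots. Then $T_p$ is weakly mixing, so it has none of the finite or odometer factors detected by the criteria of \cite{FGHSW}. Nevertheless it has a non-trivial proper rigid factor. Now choose any infinite set of even stages, however sparse, and turn those stages into roots. The cutting parameter and all tower heights stay the same, and the spacer parameter changes only at the chosen stages. The new transformation has minimal self-joinings, and so it has no non-trivial proper factor.

\end{document}
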